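\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bz}{\mathbf{z}}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Validity of Whitham's modulation equations for water waves of finite amplitude}
\author{Claude}
\date{Autonomous unpublished manuscript}
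\maketitle

\begin{abstract}
We study slow modulations of periodic travelling gravity waves over a flat bottom, in any dimension. In 1967 Whitham derived a system of conservation laws that is expected to govern them. For analytic modulations we prove that exact solutions of the water wave problem follow this system, phase included, with error $O(\eps)$ for times of order $1/\eps$. Here $\eps$ is the ratio of the wavelength to the modulation length. The amplitude need not be small, and neither stability of the waves nor hyperbolicity of Whitham's system is assumed. The proof rests on bounds for the terms of the two-scale expansion that are explicit in the expansion order. The same result is obtained for generalized Korteweg--de Vries equations.
\end{abstract}

\section{Introduction}

Slowly modulated wave trains occur throughout the theory of nonlinear dispersive equations, and Whitham's averaging method \cite{W65,W67,W74} is the standard tool for describing them. It predicts that wave number, amplitude and mean flow obey a first order system of conservation laws in the slow variables $\eps t$, $\eps x$. The underlying two-scale expansion was constructed formally by Luke \cite{Luke}. For the method to be \emph{valid}, exact solutions must stay close to the predicted wave train for a time of order $1/\eps$. The difficulty is that energy estimates lose a factor $e^{Ct}$, which no fixed order of the expansion can compensate. Since periodic waves are often unstable, this loss cannot in general be avoided.

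Validity is known in several situations with additional structure. For equations of nonlinear Schr\"odinger type the waves are orbits of a gauge symmetry, so that the oscillation can be factored out; see \cite{Gerard,DS,BKS,BKZ}. For the Korteweg--de Vries (KdV) equation one has inverse scattering \cite{LL,DVZ}. Lebeau \cite{Lebeau} treated the semilinear wave equation with a power nonlinearity, and \cite{DSSS} treats stable waves of dissipative systems. For general equations of KdV type, the modulation system has been justified at the level of the spectrum of the linearization \cite{BNR}. For water waves, the nonlinear approximation theorems concern packets whose amplitude tends to zero with $\eps$ \cite{TW,DSW}, and the instability that Whitham's equations predict for small waves has been confirmed spectrally \cite{BM,BMV}. To the best of our knowledge, their validity for water waves of fixed amplitude has remained open, even for analytic data, and the same is true for non-integrable KdV equations. This article proves it for analytic modulations.

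We take our strategy from the work of Melenk, Xenophontos and Oberbroeckling \cite{MXO} on singularly perturbed systems. They bound each term of a multiscale expansion explicitly in its order, truncate at an order proportional to the reciprocal of the scale ratio, and control the remainder by the basic energy estimate. In our problem such a truncation leaves a residual $e^{-b/\eps}$, which outweighs $e^{Ct}$ up to a time of order $1/\eps$. For semilinear equations, this use of an exponentially accurate expansion goes back to G\'erard \cite{Gerard} and Lebeau \cite{Lebeau}. Two further points have to be settled here. The expansion has to be bounded in the presence of a free surface and of a mean flow. Moreover, the problem is quasilinear and its linearization loses derivatives, so that Gronwall's lemma does not suffice. We replace it by a Newton iteration on strips whose width decays exponentially in time.

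Section~\ref{sec:model} contains the equations and the main theorem. The expansion is constructed in Section~\ref{sec:expansion}, and its remainder is estimated in Section~\ref{sec:remainder}. Section~\ref{sec:kdv} deals with KdV equations. The facts that we need about a single periodic wave are proved in Appendix~\ref{app}.

We write $\T=\R/2\pi\Z$ and $\T_\eps=\R^d/(2\pi/\eps)\Z^d$. The mean over $\theta\in\T$ is $\av{\cdot}$, and $\nabla$ is the horizontal gradient. For complex vectors occurring in the equations, $|u|^2$ means $u\cdot u$. Constants $C$, $b>0$ may change from line to line, but never depend on $\eps$ or on the expansion order. If a holomorphic map between Banach spaces is bounded by $c$ on a ball of radius $r$, then Cauchy's inequality and polarization show that
\begin{equation}\label{eq:taylor}
\text{the $n$-linear term of its Taylor series at the centre has norm}\ \le c\,(e/r)^n .
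\end{equation}

\section{The Model Problem and Main Results}\label{sec:model}

Let $d\ge1$ and $g>0$. The fluid occupies the region $0<y<\eta(t,x)$, $x\in\R^d$, and its velocity potential $\phi$ satisfies
\begin{equation}\label{eq:ww}
\begin{gathered}
\Delta\phi+\phi_{yy}=0\quad(0<y<\eta),\qquad \phi_y=0\quad(y=0),\\
\eta_t+\nabla\phi\cdot\nabla\eta-\phi_y=0,\qquad
\phi_t+\tfrac12(|\nabla\phi|^2+\phi_y^2)+g\eta=0\quad(y=\eta).
\end{gathered}
\end{equation}
A solution is determined by $U=(\eta,\psi)$, where $\psi=\phi|_{y=\eta}$. With $T=\eps t$ and $X=\eps x$, a modulated wave train has the form
\begin{equation}\label{eq:ansatz}
\eta=S(T,X,\theta),\qquad \phi=\eps^{-1}\Psi(T,X)+\Phi(T,X,\theta,y),\qquad \theta=\eps^{-1}\Theta(T,X),
\end{equation}
where $S$ and $\Phi$ are $2\pi$-periodic in $\theta$. Set
\begin{equation}\label{eq:phases}
k=\nabla\Theta,\qquad \omega=-\Theta_T,\qquad \beta=\nabla\Psi,\qquad \gamma=-\Psi_T,
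\end{equation}
and
\[
D_t=-\omega\partial_\theta+\eps\partial_T,\qquad D=k\partial_\theta+\eps\nabla,\qquad u=\beta+D\Phi,\qquad w=\Phi_y .
\]
By the chain rule, the left-hand sides of \eqref{eq:ww} become
\begin{equation}\label{eq:E}
\begin{aligned}
E_1&=D\cdot u+w_y, & E_3&=(D_tS+u\cdot DS-w)|_{y=S},\\
E_2&=w|_{y=0}, & E_4&=\big({-\gamma}+D_t\Phi+\tfrac12(|u|^2+w^2)\big)|_{y=S}+gS .
\end{aligned}
\end{equation}
Whenever norms are taken or $S$ is varied, we regard functions on $0<y<S$ as functions of $s=y/S\in[0,1]$. Then $E=(E_1,\dots,E_4)$ makes sense for complex $S$ without zeros, and the unknown
\[
z=(S,\Phi,k,\beta,\omega,\gamma)\quad\text{takes values in}\quad Z=C^{2,1/2}(\T)\times C^{2,1/2}(\T\times[0,1])\times\C^{2d+2}.
\]
The mean depth, the wave action and their fluxes are
\[
h=\av{S},\qquad A=\Big\langle\int_0^S\Phi_\theta\,dy\Big\rangle,\qquad
\mathbf m=\Big\langle\int_0^Su\,dy\Big\rangle,\qquad \mathbf j=\Big\langle\int_0^S\Phi_\theta\,u\,dy\Big\rangle .
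\]

\begin{defn}\label{def}
\begin{enumerate}
\item A \emph{Stokes wave} is a real, smooth $z\in Z$ that solves $E=0$ with $\eps=0$, such that $k\ne0$, $S$ is positive, even and not constant, and $\Phi$ is odd in $\theta$.
\item Consider the solutions $(\dot S,\dot\Phi,\dot\omega,\dot\gamma)$ of the linearization of these equations at a Stokes wave, with $k$ and $\beta$ fixed. The wave is \emph{nondegenerate} if those with $\dot h=\dot A=0$ are spanned by the variations that come from translating $\theta$ and from adding a constant to $\Phi$.
\item An \emph{analytic modulation} is a real analytic map $z^0:\T^d\to Z$ whose values are nondegenerate Stokes waves, with $k=\nabla\Theta^0$ and $\beta=\nabla\Psi^0$. Here $\Psi^0$ and $\Theta^0-\bar k\cdot X$ are periodic, for some $\bar k\in\Z^d$.
\end{enumerate}
\end{defn}

Near a nondegenerate wave, the Stokes waves are parametrized analytically by $(k,\beta,h,A)$; see Section~\ref{sec:derivation}. Thus $\omega$, $\gamma$, $\mathbf m$, $\mathbf j$ are locally functions of these variables, and \emph{Whitham's equations}
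\begin{equation}\label{eq:whitham}
k_T+\nabla\omega=0,\qquad \beta_T+\nabla\gamma=0,\qquad h_T+\nabla\cdot\mathbf m=0,\qquad A_T+\nabla\cdot\mathbf j=0
\end{equation}
form a closed evolution system. We always assume $1/\eps\in\N$, which makes \eqref{eq:ansatz} periodic in $x$.

\begin{thm}\label{thm:main}
Let $z^0$ be an analytic modulation. There are $T_1,\eps_0,C>0$ such that the following holds.
\begin{enumerate}[(i)]
\item The system \eqref{eq:whitham} has an analytic solution $z_0$ on $[0,T_1]\times\T^d$ with initial value $z^0$. Let $S_0,\Phi_0$ be its profiles and $\Theta_0,\Psi_0$ its phases, with initial values $\Theta^0,\Psi^0$.
\item For $\eps\le\eps_0$, the problem \eqref{eq:ww} has a real solution $(\eta,\psi)$ on $[0,T_1/\eps]\times\T_\eps$, analytic in $x$, such that
\[
\|\eta-S_0\|_{W^{2,\infty}(\T_\eps)}+\big\|\psi-\eps^{-1}\Psi_0-\Phi_0|_{s=1}\big\|_{W^{2,\infty}(\T_\eps)}\le C\eps
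\qquad\text{for }0\le t\le T_1/\eps .
\]
The functions with index $0$ are evaluated at $T=\eps t$, $X=\eps x$, $\theta=\Theta_0(\eps t,\eps x)/\eps$.
\end{enumerate}
\end{thm}
\begin{proof}
See Section~\ref{sec:proof}. Theorems~\ref{thm:expansion} and \ref{thm:remainder} give more, namely an expansion to all orders with an exponentially small remainder.
\end{proof}

Nondegeneracy is the generic situation.

\begin{prop}\label{prop:nondeg}
\begin{enumerate}[(i)]
\item For all $k\neq0$, $\beta$ and $h>0$, the Stokes waves that bifurcate from the flat state are nondegenerate when their amplitude is small enough.
\item On a real analytic curve of Stokes waves that contains one nondegenerate wave, the degenerate waves occur at isolated parameter values.
\end{enumerate}
\end{prop}
\begin{proof}
See Appendix~\ref{app:nondeg}.
\end{proof}

\begin{remark}
The theorem applies whether \eqref{eq:whitham} is hyperbolic or not. In particular, it covers the Benjamin--Feir regime $|k|h>1.363\ldots$ of small waves. Neither the amplitude nor the variation of $z^0$ has to be small. On the other hand, $T_1$ may be shorter than the life span of $z_0$, and the initial value of our solution contains specific correctors of size $O(\eps)$. We make no claim for other initial values, for modulations that are merely smooth, or for infinite depth.
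\end{remark}

\section{The asymptotic expansion}\label{sec:expansion}

We first solve $E=0$ in formal powers of $\eps$. Let $\tau_\vartheta$ denote the translation $\theta\mapsto\theta+\vartheta$, acting on $Z$.

\begin{thm}\label{thm:expansion}
Let $z^0$ be an analytic modulation. There are formal series $z=\sum\eps^jz_j$, $\Theta=\sum\eps^j\Theta_j$, $\Psi=\sum\eps^j\Psi_j$ with $z_0=z^0$, $\Theta=\Theta^0$, $\Psi=\Psi^0$ at $T=0$, and with the following properties.
\begin{enumerate}[(i)]
\item They satisfy \eqref{eq:phases} and $E=0$. The coefficients are real for real arguments. They are periodic in $X$, except for the term $\bar k\cdot X$ in $\Theta_0$.
\item The leading term $z_0$ is a family of Stokes waves that solves \eqref{eq:whitham}, and $\Theta_j=\Psi_j=0$ for odd $j$.
\item There are $C,\delta>0$ such that $(T,X,\vartheta)\mapsto\tau_\vartheta z_j(T,X)$ is holomorphic for $|T|,|\im X|,|\im\vartheta|<\delta$, and there
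\begin{equation}\label{eq:gevrey}
\|\tau_\vartheta z_j(T,X)\|_Z\le C(Cj)^j\qquad\forall j\in\N_0 .
\end{equation}
\end{enumerate}
\end{thm}
\begin{proof}
See Section~\ref{sec:proof-expansion}.
\end{proof}

\subsection{Conservation laws with a singularly perturbed constraint}

For a function $z(T,X)$, $X\in\T^n$, and a fixed $m\in\N$, let $\bz=((\eps\partial_{T,X})^\alpha z)_{|\alpha|\le m}$. For $\eps=0$ this is $(z,0)$.

\begin{lem}\label{lem:abstract}
Let $\mathcal Z$, $\mathcal Z'$ be complex Banach spaces and let $z^0:\T^n\to\mathcal Z$ be real analytic. Let $\cG(X,\bz)\in\mathcal Z'$ and $\cQ^0(\bz),\dots,\cQ^n(\bz)\in\C^r$ be holomorphic near the points $(X,z^0(X),0)$. Assume that at each of these points $\cG=0$ and
\[
L=\partial_z(\cG,\cQ^0):\mathcal Z\to\mathcal Z'\times\C^r
\]
is an isomorphism. Then the problem
\begin{equation}\label{eq:abstract}
\cG(X,\bz)=0,\qquad \partial_T\cQ^0(\bz)+\sum_{i=1}^n\partial_{X_i}\cQ^i(\bz)=0,\qquad \cQ^0(\bz)|_{T=0}=\cQ^0(z^0,0)
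\end{equation}
has exactly one formal solution $\sum\eps^jz_j$ with coefficients holomorphic near $\{0\}\times\T^n$ and $z_0|_{T=0}=z^0$. On a complex neighborhood of this set that does not depend on $j$, one has $\|z_j\|\le C(Cj)^j$.
\end{lem}
\begin{proof}
\emph{Step 1: the leading term.} For $\eps=0$, the implicit function theorem expresses the solutions of $\cG=0$ near $z^0(X)$ as holomorphic functions of $X$ and $Q=\cQ^0$. The second equation in \eqref{eq:abstract} becomes an analytic first order system for $Q$, and the Cauchy--Kovalevskaya theorem gives a unique $z_0$. Choose $\delta>0$ so small that on $\{|T|<\delta,\ |\im X|<\delta\}$ the functions $z_0$ and $L^{-1}$, now evaluated at $z_0$, are holomorphic and bounded, and $\cG$, $\cQ^i$ are uniformly bounded on balls of a fixed radius about $(z_0,0)$.

\emph{Step 2: norms.} We use Nagumo's norms (cf.\ \cite{Walter}). For $K\ge1$ put $\varrho=\delta-K|T|-|\im X|$ and
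\[
|f|_j=\sup_{\varrho>0}\ \varrho^j\|f(T,X)\| .
\]
The norm of a product satisfies $|ff'|_{i+j}\le|f|_i|f'|_j$. Cauchy's inequality on discs of radius $\varrho/(j+1)$ in $X_i$ and $\varrho/(K(j+1))$ in $T$ gives
\begin{equation}\label{eq:nagumo}
|\partial_{X_i}f|_{j+1}\le e(j+1)|f|_j,\qquad |\partial_Tf|_{j+1}\le eK(j+1)|f|_j .
\end{equation}
Integration along the segment $[0,T]$ gives $|\int_0^Tf|_j\le|f|_{j+1}/(Kj)$ for $j\ge1$. Hence
\begin{equation}\label{eq:integral}
\Big|\int_0^T\partial_{X_i}f\Big|_j\le\frac{2e}{K}|f|_j\qquad(j\ge1).
\end{equation}

\emph{Step 3: the recursion.} Write $z=z_0+v$ and $\bz=(z_0+v,\mathbf w)$, where $\mathbf w$ collects the entries with $|\alpha|\ge1$. For $F=\cG,\cQ^0,\dots,\cQ^n$ write
\[
F(\bz)=F(z_0,0)+\partial_zF(z_0,0)v+R_F .
\]
The series $R_F$ consists of a term linear in $\mathbf w$ and of terms of degree at least two in $(v,\mathbf w)$. Its coefficient $R_{F,j}$ therefore involves only $z_0,\dots,z_{j-1}$. For $j\ge1$, the problem \eqref{eq:abstract} is equivalent to
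\begin{equation}\label{eq:recursion}
Lz_j+\Big(0,\sum_i\int_0^T\partial_{X_i}(\partial_z\cQ^i\,z_j)\Big)
=-\Big(R_{\cG,j},\ R_{\cQ^0,j}+\sum_i\int_0^T\partial_{X_i}R_{\cQ^i,j}\Big).
\end{equation}
By \eqref{eq:integral} we can fix $K$, independently of $j$, so that \eqref{eq:recursion} is solved by a Neumann series, with
\begin{equation}\label{eq:solve}
|z_j|_j\le C\sum_F|R_{F,j}|_j .
\end{equation}
The same argument with smaller $\delta$ proves uniqueness.

\emph{Step 4: the bound.} Fix $M\in\N$, let $0<\kappa\le1/(eK)$, and set
\[
\|f\|_J=\sum_{j=1}^J(\kappa/M)^j|f_j|_j\qquad(0\le J\le M).
\]
These norms are submultiplicative on series without constant term. Since $j+1\le M$ for all terms that occur, \eqref{eq:nagumo} gives
\[
\|\eps\partial f\|_J\le eK\kappa\,(|f_0|_0+\|f\|_{J-1})
\]
for each first derivative $\partial$. Consequently $\|\mathbf w\|_J\le C\kappa(1+\|v\|_{J-1})$. If $\kappa$ and $\|v\|_{J-1}$ are below a threshold independent of $M$, we can sum the Taylor series of $F$ by \eqref{eq:taylor}, and find $\|R_F\|_J\le C(\kappa+\|v\|_{J-1}^2)$. With \eqref{eq:solve} we obtain
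\[
\|v\|_J\le C_1(\kappa+\|v\|_{J-1}^2),
\]
where $C_1$ does not depend on $J$, $M$, $\kappa$. Fix $\kappa$ so small that $4C_1^2\kappa\le1$ and that $\kappa$ and $2C_1\kappa$ are below the threshold. Induction on $J$ yields $\|v\|_M\le2C_1\kappa$. In particular $|z_M|_M\le C(M/\kappa)^M$ for every $M$, which is the assertion on the set $\{\varrho>\delta/2\}$.
\end{proof}

\subsection{Derivation of the asymptotic expansion}\label{sec:derivation}

The next lemma states the exact balance of mass and of wave action; cf.\ \cite{Hayes,W74}.

\begin{lem}\label{lem:identities}
For arbitrary $z(T,X)$,
\begin{align*}
\eps(h_T+\nabla\cdot\mathbf m)&=\Big\langle\int_0^SE_1\,dy+E_2+E_3\Big\r\rangle,\\
\eps(A_T+\nabla\cdot\mathbf j)&=\Big\langle\int_0^S\Phi_\theta E_1\,dy+\Phi_\theta|_{y=0}\,E_2+\Phi_\theta|_{y=S}\,E_3-S_\theta E_4\Big\rangle .
\end{align*}
\end{lem}
\begin{proof}
By analytic continuation it suffices to consider real $z$. For any function $\chi$, Leibniz' rule and an integration by parts in $y$ give
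\[
D_t\!\int_0^S\!\chi\,dy+D\cdot\!\int_0^S\!\chi u\,dy=\int_0^S\!(D_t\chi+u\cdot D\chi+w\chi_y+\chi E_1)\,dy+\chi|_{y=0}E_2+\chi|_{y=S}E_3 .
\]
We take means, using $\av{D_tf}=\eps\av f_T$ and $\av{Df}=\eps\nabla\av f$. The choice $\chi=1$ gives the first identity. For $\chi=\Phi_\theta$, the sum $D_t\chi+u\cdot D\chi+w\chi_y$ is the $\theta$-derivative of $-\gamma+D_t\Phi+\frac12(|u|^2+w^2)+gy$. This function equals $E_4$ at $y=S$, so the integral of its $\theta$-derivative has mean $-\av{S_\theta E_4}$.
\end{proof}

At $\eps=0$ these identities impose two relations on $E$. We account for them by two auxiliary unknowns $\lambda=(\lambda_1,\lambda_2)$, and we remove the two symmetries by two normalizations. For an odd function $p(\theta)$ and $\vartheta\in\T$, define on $\mathcal Z=Z\times\C^2$
\begin{equation}\label{eq:GQ}
\begin{gathered}
\cG=\big(E_1,\ E_2,\ E_3-\lambda_1,\ E_4-\lambda_2S_\theta,\ \av{S\,\tau_\vartheta p},\ \av{\Phi|_{s=1}}\big),\\
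\cQ^0=(k,\beta,h,A),\qquad \cQ^i=(\omega\mathbf e_i,\gamma\mathbf e_i,\mathbf m_i,\mathbf j_i)\quad(1\le i\le d),
\end{gathered}
\end{equation}
where $\mathbf e_i$ are the unit vectors. These are holomorphic functions of $\bz$, with $m=2$, and $\cG$ takes values in
\[
\mathcal Z'=C^{0,1/2}(\T\times[0,1])\times C^{1,1/2}(\T)^3\times\C^2 .
\]
If $\cG=0$, and either $\eps=0$ or the conservation laws in \eqref{eq:abstract} hold, then Lemma~\ref{lem:identities} gives
\begin{equation}\label{eq:lambda}
\lambda_1=0,\qquad \lambda_2\av{S_\theta^2}=0 .
\end{equation}

\begin{lem}\label{lem:iso}
Consider a Stokes wave with $\av{S_\theta p}\ne0$, and let $\eps=0$, $\lambda=0$, $\vartheta=0$. Then $L=\partial_{(z,\lambda)}(\cG,\cQ^0)$ is a Fredholm operator of index zero. It is an isomorphism if and only if the wave is nondegenerate.
\end{lem}
\begin{proof}
See Appendix~\ref{app:iso}.
\end{proof}

The problem \eqref{eq:abstract}, \eqref{eq:GQ} is invariant under complex conjugation, under simultaneous translation of $\theta$ and $\vartheta$, and under the reflection
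\begin{equation}\label{eq:reflection}
S(\theta)\mapsto S(-\theta),\qquad \Phi(\theta)\mapsto-\Phi(-\theta),\qquad (\eps,\vartheta,\lambda)\mapsto-(\eps,\vartheta,\lambda).
\end{equation}
Indeed, apart from reversing $\theta$, the reflection changes the signs of $w,E_1,E_2,E_3$ and leaves $u$, $\Phi_\theta$, $E_4$ and all $\cQ^i$ unchanged.

Now take $\eps=0$, a nondegenerate wave, and a trigonometric polynomial $p$. By the implicit function theorem, $(\cG,\cQ^0)=(0,Q)$ has a locally unique solution, which is analytic in $(Q,\vartheta)$. By \eqref{eq:lambda} it has $\lambda=0$. By uniqueness it is real, it depends on $\vartheta$ by translation, and for $\vartheta=0$ it has the parities of a Stokes wave. So its profiles are analytic in $\theta$, and hence smooth, because $E_1=0$. This is the parametrization used in \eqref{eq:whitham}.

\subsection{Proof of Theorem~\ref{thm:expansion}}\label{sec:proof-expansion}

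Let $p(X,\cdot)$ be a partial Fourier sum of $\partial_\theta S^0(X,\cdot)$, of an order so high that $\av{S^0_\theta p}>0$ for all $X$. By the preceding paragraph, $(X,\vartheta)\mapsto(\tau_\vartheta z^0(X),0)\in\mathcal Z$ is real analytic. We apply Lemma~\ref{lem:abstract} to this map and to \eqref{eq:GQ}, with $n=d+1$, $X_{d+1}=\vartheta$ and $\cQ^{d+1}=0$. Its hypotheses hold by Lemma~\ref{lem:iso}.

The series $\av{S_\theta^2}$ is invertible near $T=0$. Hence \eqref{eq:lambda} gives $\lambda=0$, and so $E=0$. By uniqueness, the formal solution has the three invariances listed above. It is therefore real, and its dependence on $\vartheta$ is by translation, which proves (iii). By \eqref{eq:reflection}, $z_0$ consists of Stokes waves, and $\omega_j=\gamma_j=0$ for odd $j$. The conservation laws in \eqref{eq:abstract} reduce to \eqref{eq:whitham} at order zero. Finally, put
\[
\Theta=\Theta^0-\int_0^T\omega,\qquad \Psi=\Psi^0-\int_0^T\gamma .
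\]
The conservation laws and initial conditions for $k$ and $\beta$ give $k=\nabla\Theta$ and $\beta=\nabla\Psi$ at every order. \qed

\section{Remainder estimates}\label{sec:remainder}

Let $z^M,\Theta^M,\Psi^M$ be the sums of the terms with $j\le M$. Inserting them in \eqref{eq:ansatz} gives functions $\eta^M$, $\phi^M$ and $U^M=(\eta^M,\psi^M)$. They are defined for $0\le t\le T_0/\eps$, where $T_0=\delta/4$.

\begin{thm}\label{thm:remainder}
There are $c_0,b,T_1,\eps_0,C>0$ such that for $\eps\le\eps_0$ and $M=\lfloor c_0/\eps\rfloor$ the problem \eqref{eq:ww} has a real solution $U$ on $[0,T_1/\eps]\times\T_\eps$, analytic in $x$, with $U(0)=U^M(0)$ and
\[
\|U(t)-U^M(t)\|_{W^{2,\infty}(\T_\eps)}\le Ce^{-b/\eps}\qquad\text{for }0\le t\le T_1/\eps .
\]
\end{thm}
\begin{proof}
See Section~\ref{sec:proof}.
\end{proof}

All function spaces in this section are taken over $\T_\eps$. The constants in the Sobolev, product and trace inequalities are uniform for $\eps\le1$.

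\subsection{Properties of some solution operators}

In the variables $(x,s)$, with $\varphi(x,s)=\phi(x,s\eta)$, we have $\eta(\Delta\phi+\phi_{yy})=\nabla_{x,s}\cdot P\nabla_{x,s}\varphi$, where
\[
P=\begin{pmatrix}\eta I&-s\nabla\eta\\-s\nabla\eta^{T}&(1+s^2|\nabla\eta|^2)/\eta\end{pmatrix}.
\]
The conormal derivative at $s=1$ is $\phi_y-\nabla\eta\cdot\nabla\phi$. If $\phi$ solves the first line of \eqref{eq:ww}, this derivative is denoted by $G(\eta)\psi$. Thus
\begin{equation}\label{eq:DN}
\int_{\T_\eps}\chi|_{s=1}\,G(\eta)\psi=\int_{\T_\eps\times(0,1)}P\nabla_{x,s}\varphi\cdot\nabla_{x,s}\chi\qquad\forall\chi\in H^1(\T_\eps\times(0,1)).
\end{equation}
The vertical and horizontal velocities at the surface are
\[
B(U)=\frac{G(\eta)\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\qquad V(U)=\nabla\psi-B\nabla\eta,
\]
and \eqref{eq:ww} takes the Zakharov--Craig--Sulem form (see \cite{Lannes})
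\begin{equation}\label{eq:ZCS}
U_t=\cF(U):=\Big(G(\eta)\psi,\ -g\eta-\tfrac12|\nabla\psi|^2+\tfrac12(1+|\nabla\eta|^2)B^2\Big).
\end{equation}

\begin{lem}\label{lem:DN}
Let $\ell\in\N_0$ and $R\ge1$. There are $r,C>0$, independent of $\eps$, with the following property. Let $\bar\eta\ge1/R$ be real, with $\|\bar\eta\|_{W^{\ell+1,\infty}}\le R$. On the complex ball $\|\eta-\bar\eta\|_{W^{\ell+1,\infty}}<r$, the map $\eta\mapsto G(\eta)\in\mathcal L(H^{\ell+1/2},H^{\ell-1/2})$ is holomorphic and bounded by $C$. If $\phi$ satisfies the first line of \eqref{eq:ww} with right-hand sides $E_1$, $E_2$, then
\[
\big\|(\phi_y-\nabla\eta\cdot\nabla\phi)|_{s=1}-G(\eta)\psi\big\|_{H^{\ell-1/2}}\le C\big(\|E_1\|_{L^2(0,1;H^\ell)}+\|E_2\|_{H^\ell}\big).
\]
\end{lem}
\begin{proof}
For small $r$ the real part of $P$ is uniformly positive definite. Functions that vanish at $s=1$ satisfy Poincar\'e's inequality uniformly in $\eps$. We lift $\psi$ by $e^{-(1-s)(1-\Delta)^{1/2}}\psi$ and apply the Lax--Milgram lemma to the equation and, successively, to its derivatives in $x$. This bounds $\nabla_{x,s}\varphi$ in $L^2(0,1;H^\ell)$ by $\|\psi\|_{H^{\ell+1/2}}$ and the above norms of $E_1$, $E_2$. The solution operator is holomorphic in $\eta$ because $P$ is. Both estimates now follow by duality from Green's formula, as in \eqref{eq:DN}, with test functions lifted in the same way.
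\end{proof}

Let $\cX$ be a Banach space on which the translations in $x$ act isometrically. We use spaces of functions, and spaces of operators with the action by conjugation. In the latter case $\partial^\alpha$ denotes an iterated commutator with the $\partial_{x_i}$. Set
\[
\|f\|_{\cX,\rho}=\sum_\alpha\frac{\rho^{|\alpha|}}{\alpha!}\|\partial^\alpha f\|_\cX .
\]
By Leibniz' rule, bounds for products carry over to these norms. Moreover,
\begin{equation}\label{eq:cauchy}
\sum_i\|\partial_{x_i}f\|_{\cX,\rho}=\partial_\rho\|f\|_{\cX,\rho}\le\frac{\|f\|_{\cX,\rho'}}{\rho'-\rho}\qquad(\rho<\rho').
\end{equation}
If the translates of $f$ extend holomorphically, with norm at most $c$, to complex shifts in a fixed polydisc, then Cauchy's inequality gives, for small $\rho$,
\begin{equation}\label{eq:shift}
\|f\|_{\cX,\rho}-\|f\|_\cX\le Cc\rho .
\end{equation}

\begin{lem}\label{lem:composition}
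Let the map $\mathcal M$ commute with translations, and let it be holomorphic and bounded by $c$ on the ball of radius $r$ about $f\in\cX$. If $\|f\|_{\cX,\rho}-\|f\|_\cX\le r/(4e)$, then, in the norms with index $\rho$, it is holomorphic and bounded by $2c$ on the ball of radius $r/(4e)$ about $f$.
\end{lem}
\begin{proof}
Let $f'$ lie in that ball. The power series in $x'$ of $f'(\cdot+x')-f$ has coefficients whose norms, weighted by $\rho^{|\alpha|}$, sum to at most $r/(2e)$. Insert it in the Taylor series of $\mathcal M$ at $f$. By \eqref{eq:taylor}, the $n$-th term contributes at most $2^{-n}c$ to the norm of $\mathcal M(f')$.
\end{proof}

\subsection{The residual of the truncated expansion}

Let $B^M$ and $V^M$ be the values of $\phi^M_y$ and $\nabla\phi^M$ at $y=\eta^M$, and put
\[
a^M=g+\partial_tB^M+V^M\cdot\nabla B^M .
\]
We fix $q=d+4$ and use the norm
\[
\|(\eta,\psi)\|_Y=\|\eta\|_{W^{q+2,\infty}}+\eps^{d+1}\|\psi\|_{H^{q+2}} .
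\]

\begin{lem}\label{lem:residual}
There are $c_0,\sigma_0>0$ such that the following holds for small $\eps$, $M=\lfloor c_0/\eps\rfloor$ and $0\le t\le T_0/\eps$.
\begin{enumerate}[(i)]
\item The functions $\eta^M,\eps\psi^M,B^M,V^M,a^M$ are holomorphic and bounded by $C$ for complex shifts of $(t,x)$ in a fixed polydisc. For real arguments, $\eta^M\geq1/C$ and $a^M\ge1/C$.
\item The differences $\cF(U^M)-\partial_tU^M$, $V(U^M)-V^M$, $B(U^M)-B^M$ and $\partial_t(B(U^M)-B^M)$ are bounded by $Ce^{-b/\eps}$ in the norm $\|\cdot\|_{H^q,\sigma_0}$.
\end{enumerate}
\end{lem}
\begin{proof}
We first regard $M$ as fixed and $\eps$ as a complex variable, and we replace $\delta$ by $\delta/2$ in Theorem~\ref{thm:expansion}(iii). For $|\eps|\le c/M$ and small $c$, \eqref{eq:gevrey} and Cauchy's inequality show that $\bz^M$ lies within $Cc$ of $(z_0,0)$. Hence $E(\bz^M)$ is holomorphic in this disc, with a bound independent of $M$. It vanishes to order $M+1$ at $\eps=0$. By Schwarz' lemma, it is bounded by $C(|\eps|M/c)^{M+1}$. With $c_0=c/e$ and the stated choice of $M$, this gives
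\begin{equation}\label{eq:small}
|E(\bz^M)|\le Ce^{-c_0/\eps}\qquad\text{for }|T|,|\im X|,|\im\theta|<\delta/2,\quad 0\le s\le1 .
\end{equation}
On the same set, \eqref{eq:gevrey} and $\Theta_1=\Psi_1=0$ yield
\begin{equation}\label{eq:leading}
z^M-z_0=O(\eps),\qquad \Theta^M-\Theta_0=O(\eps^2),\qquad \Psi^M-\Psi_0=O(\eps^2).
\end{equation}
Since $\Theta^M$ is real for real arguments, $|\im\Theta^M(\eps t,\eps x)|/\eps\le C|\im(t,x)|$. This proves the upper bounds in (i). By \eqref{eq:leading}, $a^M$ differs by $O(\eps)$ from the Taylor coefficient of the Stokes wave $z_0(T,X)$, which is positive by Lemma~\ref{lem:signs}. Compactness gives the lower bounds.

For (ii), fix a small complex shift and omit the superscript on $\eta$ and $\psi$. By \eqref{eq:small} and Lemma~\ref{lem:DN} with $\ell=q+1$, the function
\[
\iota=G(\eta)\psi-(B^M-V^M\cdot\nabla\eta)
\]
is $O(e^{-b/\eps})$ in $H^q$. Here and below, powers of $\eps$ are absorbed by decreasing $b$. From $\nabla\psi=V^M+B^M\nabla\eta$ we get
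\[
B(U^M)-B^M=\frac{\iota}{1+|\nabla\eta|^2},\qquad V(U^M)-V^M=-\frac{\iota\,\nabla\eta}{1+|\nabla\eta|^2},
\]
as well as $\eta_t-G(\eta)\psi=E_3-\iota$ and
\[
\psi_t+g\eta+\tfrac12|\nabla\psi|^2-\tfrac12(1+|\nabla\eta|^2)(B^M)^2=E_4+B^ME_3 .
\]
So the first three differences are $O(e^{-b/\eps})$ in $H^q$. They depend holomorphically on the shift, and Cauchy's inequality in $(t,x)$ completes the proof.
\end{proof}

By part (i), the complex translates of $U^M$ and $\partial_tU^M$ are bounded in $Y$. The maps $\cF$, $B$, $V$ are polynomials of degree at most two in $\psi$. Therefore Lemmas~\ref{lem:DN} and \ref{lem:composition} and \eqref{eq:shift} give $r_0>0$ such that, after decreasing $\sigma_0$, the following holds for $\rho\le\sigma_0\le1$.
\begin{itemize}
\item[(H)] On the ball $\|U-U^M(t)\|_{Y,\rho}\le r_0$, the maps $\cF,B,V$ with values in $H^q$, and the map $G$ with values in $\mathcal L(H^{3/2},H^{1/2})$, are bounded by $C\eps^{-2d-2}$ together with their first two derivatives. All norms here carry the index $\rho$.
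\end{itemize}

\subsection{The linearized problem}

We recall the structure of the linearization from \cite{Lannes}. Let $U$ be any real function of $(t,x)$ with $\eta>0$, smooth in $x$ and $C^1$ in $t$. Under a variation $r=(\zeta,\dot\psi)$ of $U$, the variation of $\phi$ at fixed $y$ is harmonic and has the boundary value $\xi=\dot\psi-B\zeta$. Hence
\[
\cF_1'(U)r=G(\eta)\xi-\nabla\cdot(V\zeta),\qquad
\cF_2'(U)r=-g\zeta-V\cdot\nabla\dot\psi+BV\cdot\nabla\zeta+B\,\cF_1'(U)r .
\]
It follows that $r_t=\cF'(U)r+f$ is equivalent to
\begin{equation}\label{eq:good}
W_t=\cA(U)W+(f_1,\ f_2-Bf_1),\qquad W=(\zeta,\xi),
\end{equation}
where
\[
\cA(U)W=\big(G(\eta)\xi-\nabla\cdot(V\zeta),\ -V\cdot\nabla\xi-a\zeta\big),\qquad a=g+\partial_tB+V\cdot\nabla B .
\]
Let $\cA^M$ be the same operator with the coefficients $\eta^M,V^M,a^M$. Put $\cH=L^2\times H^{1/2}$ and $\cH^1=H^1\times H^{3/2}$, and write $\|\cA\|_\rho$ for the norm with index $\rho$ over $\mathcal L(\cH^1,\cH)$. Lemmas~\ref{lem:DN} and \ref{lem:residual}(i) and \eqref{eq:shift} give
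\begin{equation}\label{eq:commutators}
\|\cA^M\|_\rho-\|\cA^M\|_0\le C\rho\qquad(\rho\le\sigma_0).
\end{equation}
The factor $\rho$ in this estimate is what keeps the radius of analyticity positive for long times.

\begin{lem}\label{lem:linear}
There are $\nu,C>0$, independent of $\eps$, with the following property. Let $\rho(t)=\sigma e^{-\nu t}$ with $0<\sigma\le\sigma_0$, and let $\|\cA(t)-\cA^M(t)\|_{\rho(t)}\le\rho(t)$ for $0\le t\le t_*\le T_0/\eps$. Then $W_t=\cA W+F$, $W(0)=0$, has a solution with
\[
\|W(t)\|_{\cH,\rho(t)}\le Ce^{\nu t}\int_0^t\|F(t')\|_{\cH,\rho(t')}\,dt'\qquad(0\le t\le t_*).
\]
It is real if $\cA$ and $F$ are real.
\end{lem}
\begin{proof}
\emph{Step 1: the energy estimate.} Let $\cA=\cA^M$, omit the superscripts, and put
\[
\cE(W)^2=\int_{\T_\eps}\big(a\zeta^2+\xi\,G(\eta)\xi+\xi^2\big).
\]
We may assume that $W$ is real. By \eqref{eq:DN} and the trace theorem, $\cE$ is equivalent to the norm of $\cH$, uniformly in $\eps$ and $t$. In the time derivative of $\cE^2$, the two terms containing $a\zeta\,G\xi$ cancel. Let $\varphi$ be the extension of $\xi$ in \eqref{eq:DN}. The other terms containing $G$, but not $F$, are
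\[
\int\xi\,(\partial_tG)\xi=\int P_t\nabla_{x,s}\varphi\cdot\nabla_{x,s}\varphi,\qquad
\int(V\cdot\nabla\xi)\,G\xi=\int P\nabla_{x,s}\varphi\cdot\nabla_{x,s}(V\cdot\nabla\varphi).
\]
Both are bounded by $C\cE^2$. For the second one, integrate by parts in $x$ and use the symmetry of $P$. The remaining transport terms are also handled by an integration by parts. We obtain
\begin{equation}\label{eq:energy}
\tfrac{d}{dt}\cE(W)\le C\cE(W)+C\|F\|_\cH .
\end{equation}
All $\partial^\alpha\cA^M$ map $\cH^1$ to $\cH$, so corresponding estimates hold for the derivatives of $W$. As usual, a parabolic regularization then gives a solution that is smooth in $x$; cf.\ \cite{Lannes}.

\emph{Step 2: analytic norms.} Let $N=\sum_\alpha\rho^{|\alpha|}\cE(\partial^\alpha W)/\alpha!$ and $N'=\partial_\rho N$. By Leibniz' rule, \eqref{eq:commutators} and \eqref{eq:cauchy},
\[
\sum_\alpha\frac{\rho^{|\alpha|}}{\alpha!}\big\|[\partial^\alpha,\cA^M]W\big\|_\cH\le C\rho\|W\|_{\cH^1,\rho}\le C\rho(N+N').
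\]
We apply \eqref{eq:energy} to each $\partial^\alpha W$, sum, and use $\dot\rho=-\nu\rho$. With a constant $C_2$ independent of $\nu$, we find
\begin{equation}\label{eq:analytic}
\tfrac{d}{dt}(e^{-\nu t}N)+(\nu-C_2)\,e^{-\nu t}(N+\rho N')\le C_2\,e^{-\nu t}\|F\|_{\cH,\rho}.
\end{equation}
To justify the summation, restrict it first to $|\alpha|\le n$. The commutators then involve derivatives of $W$ of order at most $n$, so \eqref{eq:analytic} holds for the finite sums. Integrate in $t$ and let $n\to\infty$.

\emph{Step 3: perturbation.} By assumption, $\|(\cA-\cA^M)W\|_{\cH,\rho}\le C_3(N+\rho N')$. Choose $\nu=C_2(1+2C_3)$. By \eqref{eq:analytic}, the map $F\mapsto(\cA-\cA^M)W$ has norm at most $1/2$ with respect to $\int_0^te^{-\nu t'}\|F\|_{\cH,\rho(t')}\,dt'$. A Neumann series gives the assertion.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:remainder} and \ref{thm:main}}\label{sec:proof}

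We use Newton's method with a summable loss of analyticity, in the manner of Kolmogorov. Let $T_1\le T_0$ be a number to be fixed below, and put
\[
\Lambda=\eps^{-1}e^{\nu T_1/\eps},\qquad \rho_n(t)=\tfrac12\sigma_0(1+2^{-n})e^{-\nu t}.
\]
For $t\le T_1/\eps$ we have $\rho_n\ge\sigma_0/(2\Lambda)$ and $\rho_n-\rho_{n+1}\ge2^{-n-2}\sigma_0/\Lambda$. Starting from $U_0=U^M$, define
\[
f_n=\cF(U_n)-\partial_tU_n,\qquad \partial_tr_n=\cF'(U_n)r_n+f_n,\quad r_n(0)=0,\qquad U_{n+1}=U_n+r_n .
\]
With suprema over $0\le t\le T_1/\eps$, set
\[
\alpha_n=\sup_t\|f_n\|_{H^q,\rho_n(t)},\qquad
\delta_n=\sup_t\big(\|r_n\|_{Y,\rho_{n+1}(t)}+\|\partial_tr_n\|_{Y,\rho_{n+1}(t)}\big).
\]
Lemma~\ref{lem:residual} gives $\alpha_0\le Ce^{-b/\eps}$, and we keep this value of $b$. Below, $\mu$ is a sufficiently large exponent that depends only on $d$. For small $\eps$, constants are absorbed in powers of $\Lambda$.

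Suppose that
\begin{equation}\label{eq:induction}
e^{-b/\eps}\le\Lambda^{-\mu},\qquad \sum_{j<n}\delta_j\le\Lambda^{-\mu}.
\end{equation}
Then $U_n$ lies in the ball of (H). Since $\partial_tB(U_n)=B'(U_n)\partial_tU_n$ and $H^{q-1}\subset W^{1,\infty}$, (H) and Lemma~\ref{lem:residual}(ii) give
\[
\|\cA(U_n)-\cA^M\|_{\rho_n}\le C\eps^{-4d-4}\Big(e^{-b/\eps}+\sum_{j<n}\delta_j\Big)\le\rho_n .
\]
So Lemma~\ref{lem:linear} applies to \eqref{eq:good}. It yields a real $r_n$, and it bounds $\|r_n\|_{L^2,\rho_n}$ by $\alpha_n$ times a fixed power of $\Lambda$.

By \eqref{eq:cauchy} and Sobolev's inequality, we can bound $r_n$ in $Y$ at the radius $(\rho_n+\rho_{n+1})/2$, at the cost of a fixed power of $2^n\Lambda$. The equation and (H) then bound $\partial_tr_n$ in $H^q$ at that radius. A second use of \eqref{eq:cauchy} bounds it in $Y$ at the radius $\rho_{n+1}$. Thus
\begin{equation}\label{eq:step1}
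\delta_n\le(2^n\Lambda)^\mu\alpha_n .
\end{equation}
Next, $f_{n+1}=\cF(U_n+r_n)-\cF(U_n)-\cF'(U_n)r_n$. If \eqref{eq:induction} holds with $n+1$ in place of $n$, then (H) gives
\begin{equation}\label{eq:step2}
\alpha_{n+1}\le\Lambda^\mu\delta_n^2 .
\end{equation}
In terms of $x_n=4^{(n+1)\mu}\Lambda^{3\mu}\alpha_n$, the estimates \eqref{eq:step1} and \eqref{eq:step2} imply
\[
\delta_n\le\Lambda^{-2\mu}x_n,\qquad x_{n+1}\le x_n^2 .
\]

We now fix $T_1=\min\{T_0,\ b/(6\mu\nu)\}$. Then $\Lambda^{3\mu}\le\eps^{-3\mu}e^{b/(2\eps)}$. For small $\eps$, the first condition in \eqref{eq:induction} holds, and $x_0\le Ce^{-b/(3\eps)}\le1/2$. By induction, $x_n\le x_0^{2^n}$ and $\sum_{j\le n}\delta_j\le2\Lambda^{-2\mu}x_0$, so that \eqref{eq:induction} holds for all $n$.

Hence $U_n$ and $\partial_tU_n$ converge at the radius $\frac12\sigma_0e^{-\nu t}$, uniformly in $t$, and $f_n\to0$. The limit $U$ solves \eqref{eq:ZCS}, and $\|U-U^M\|_Y\le Ce^{-b/(3\eps)}$. This proves Theorem~\ref{thm:remainder}.

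Part (i) of Theorem~\ref{thm:main} is contained in Theorem~\ref{thm:expansion}. By \eqref{eq:leading}, $U^M$ differs from the modulated wave in part (ii) by $O(\eps)$, uniformly on a complex strip of fixed width in $x$. The same bound therefore holds in $W^{2,\infty}$, and Theorem~\ref{thm:remainder} completes the proof. \qed

\section{Generalized Korteweg--de Vries equations}\label{sec:kdv}

Lemma~\ref{lem:abstract} is not tied to water waves. Let $f$ be real analytic on $\R$, and consider
\begin{equation}\label{eq:kdv}
v_t+(f(v)+v_{xx})_x=0 .
\end{equation}
For $v=S(T,X,\Theta/\eps)$, the left-hand side is $E=D_tS+D(f(S)+D^2S)$. A \emph{wave} is a real solution $(S,k,\omega)$ of $E=0$ with $\eps=0$, such that $k\ne0$ and $S$ is even and not constant. It is \emph{nondegenerate} if the solutions $(\dot S,\dot\omega)$ of the linearized equation with $\av{\dot S}=\av{S\dot S}=0$ are the multiples of $(S_\theta,0)$. With $F'(v)=vf'(v)$, Whitham's equations are
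\begin{equation}\label{eq:kdvwhitham}
k_T+\omega_X=0,\qquad \av S_T+\av{f(S)}_X=0,\qquad \av{\tfrac12S^2}_T+\av{F(S)-\tfrac32k^2S_\theta^2}_X=0 .
\end{equation}

\begin{thm}
Consider a real analytic map from $\T$ to $C^3(\T)\times\R^2$ whose values are nondegenerate waves, with $k=\Theta^0_X$ and $\Theta^0-\bar kX$ periodic for some $\bar k\in\Z$. There are $T_1,\eps_0,C>0$ such that \eqref{eq:kdvwhitham} has an analytic solution on $[0,T_1]$ with these initial values, with profile $S_0$ and phase $\Theta_0$. For $\eps\le\eps_0$, \eqref{eq:kdv} has a solution on $[0,T_1/\eps]\times\T_\eps$ that satisfies
\[
\big|v(t,x)-S_0\big(\eps t,\eps x,\Theta_0(\eps t,\eps x)/\eps\big)\big|\le C\eps .
\]
\end{thm}
\begin{proof}
The unknown is $(S,k,\omega,\lambda_1,\lambda_2)\in C^3(\T)\times\C^4$, and $m=3$. We replace \eqref{eq:GQ} by
\begin{gather*}
\cG=\big(E-\lambda_1-\lambda_2S,\ \av{S\,\tau_\vartheta p}\big),\qquad \cQ^0=\big(k,\av S,\av{\tfrac12S^2}\big),\\
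\cQ^1=\big(\omega,\ \av{f(S)+D^2S},\ \av{F(S)+SD^2S-\tfrac12(DS)^2}\big).
\end{gather*}
The last two components of $\eps(\partial_T\cQ^0+\partial_X\cQ^1)$ equal $\av E$ and $\av{SE}$. This replaces Lemma~\ref{lem:identities}. It forces $\lambda=0$, because $1$ and $S$ are linearly independent.

The operator $L$ is a compact perturbation of $k^3\partial_\theta^3:C^3\to C^0$, bordered by four unknowns and four equations. So it has index zero. On its kernel $\dot\lambda=0$, by the linearization of the two identities at $\eps=0$, and nondegeneracy shows that the kernel is trivial. The reflection is $S(\theta)\mapsto S(-\theta)$, $(\eps,\vartheta,\lambda)\mapsto-(\eps,\vartheta,\lambda)$.

The arguments of Section~\ref{sec:proof-expansion} and the proofs of \eqref{eq:small} and \eqref{eq:leading} now apply without change. They give a function $v^M$ with uniformly bounded derivatives. It is within $O(\eps)$ of the modulated wave, and it solves \eqref{eq:kdv} up to $O(e^{-b/\eps})$ in $H^2(\T_\eps)$.

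Let $v$ be the local solution with $v(0)=v^M(0)$, and let $r=v-v^M$. Up to the residual,
\[
r_t+r_{xxx}+f'(v^M+r)r_x+\big(f'(v^M+r)-f'(v^M)\big)v^M_x=0 .
\]
As long as $\|r\|_{H^2}\le1$, the solution can be continued, and the usual energy estimate gives
\[
\tfrac d{dt}\|r\|_{H^2}\le C_4\|r\|_{H^2}+Ce^{-b/\eps}.
\]
Hence $\|r\|_{H^2}\le Ce^{-b/(2\eps)}$ for $t\le T_1/\eps$, if $T_1\le b/(2C_4)$.
\end{proof}

\appendix
\section{Some results on Stokes waves}\label{app}

For a Stokes wave, define the relative speed at the surface and the Taylor coefficient by
\[
c=-\omega+k\cdot u|_{y=S},\qquad a=g+c\,\partial_\theta(w|_{y=S}).
\]
Let $\Delta_k=|k|^2\partial_\theta^2+\partial_y^2$. The following facts are classical; for the sign of $a$ see \cite{Wu,Lannes}.

\begin{lem}\label{lem:signs}
The function $c$ has no zeros, and $a>0$.
\end{lem}
\begin{proof}
Define the stream function $\Sigma$ by $\Sigma_y=-\omega+k\cdot u$ and $\Sigma_\theta=-w$. It satisfies $\Delta_k\Sigma=0$ and is constant on the bottom and on the surface. If the two constants were equal, $\Sigma$ would be constant. Then $\Phi$ would be constant, and so would $S$, by $E_4=0$. Hence they differ, and Hopf's lemma gives $c=\Sigma_y|_{y=S}\ne0$.

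The pressure $\Pi=\gamma+\omega\Phi_\theta-\frac12(|u|^2+w^2)-gy$ satisfies $\Delta_k\Pi\le0$. It vanishes on the surface, and $\Pi_y=-g$ on the bottom. So its minimum is attained on the surface, and Hopf's lemma gives $-\Pi_y>0$ there. By $E_3=0$, the value of $-\Pi_y$ on the surface is $a$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:iso}}\label{app:iso}

Let $(\zeta,\dot\Phi)$ be a variation of $(S,\Phi)$ at fixed $s$. The variation at fixed $y$ is $\chi=\dot\Phi-sw\zeta$, and $(\zeta,\dot\Phi)\mapsto(\zeta,\chi)$ is an isomorphism. For fixed $k,\beta,\omega,\gamma$,
\begin{equation}\label{eq:linE}
\begin{aligned}
\dot E_1&=\Delta_k\chi,&\dot E_3&=\partial_\theta(c\zeta)-(\chi_y-|k|^2S_\theta\chi_\theta)|_{y=S},\\
\dot E_2&=\chi_y|_{y=0},&\dot E_4&=c\,\partial_\theta(\chi|_{y=S})+a\zeta .
\end{aligned}
\end{equation}
The term $a\zeta$ is compact, and without it the system is triangular. By Schauder theory, $\chi\mapsto(\Delta_k\chi,\chi_y|_{y=0},\chi|_{y=S})$ is an isomorphism. Since $c$ has no zeros, $c\partial_\theta$ and $\partial_\theta(c\,\cdot)$ have index zero from $C^{2,1/2}(\T)$ to $C^{1,1/2}(\T)$. So \eqref{eq:linE} has index zero. The operator $L$ has $2d+4$ further scalar unknowns and as many further scalar equations, so its index is zero as well.

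On the kernel of $L$ we have $\dot k=\dot\beta=0$ and $\dot h=\dot A=0$. Linearizing Lemma~\ref{lem:identities}, with $\eps=0$, at a point where $E=0$ gives $\dot\lambda_1=0$ and then $\dot\lambda_2\av{S_\theta^2}=0$. Thus the kernel consists of those solutions in Definition~\ref{def}(2) with $\dot h=\dot A=0$ that satisfy
\[
\av{\dot Sp}=\av{\dot\Phi|_{s=1}}=0 .
\]
Since $\av{S_\theta p}\ne0$, these two conditions define a complement of the span of the two symmetries. \qed

\subsection{Proof of Proposition~\ref{prop:nondeg}}\label{app:nondeg}

(i) Let $\omega_*^2=g|k|\tanh(|k|h)$. The waves of small amplitude $\alpha$ and mean depth $h$ (see \cite{Struik,BMV}) satisfy, in every $C^\ell$ norm, $\Phi=O(\alpha)$ and
\[
S=h+\alpha\cos\theta+O(\alpha^2),\qquad \Phi|_{s=1}=\frac{\alpha g}{\omega_*}\sin\theta+O(\alpha^2),\qquad \omega=k\cdot\beta+\omega_*+O(\alpha).
\]
Write $\zeta=\dot S$ and $\xi=\dot\Phi|_{s=1}$. We must show that the linearized equations have only the trivial solution under the conditions
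\[
\av\zeta=\av\xi=\av{\zeta\sin\theta}=0,\qquad \dot A=0 .
\]
Note that $A=\av{S\,\partial_\theta(\Phi|_{s=1})}$. We use $\varpi=\alpha\dot\omega$ as an unknown and divide $\dot A$ by $\alpha$. The resulting operator converges in norm as $\alpha\to0$. The limit has closed range, by the argument for \eqref{eq:linE} with $c=-\omega_*$. So it suffices to show that the limit is injective.

The limiting equations are
\[
-\omega_*\zeta_\theta-G_0\xi+\varpi\sin\theta=0,\qquad
-\omega_*\xi_\theta+g\zeta-\dot\gamma-\frac{g\varpi}{\omega_*}\cos\theta=0,
\]
where $G_0$ multiplies the $j$-th Fourier mode by $|jk|\tanh(|jk|h)$. Taking means gives $\dot\gamma=0$. The modes with $|j|\ge2$ vanish, because $g|jk|\tanh(|jk|h)<j^2\omega_*^2$. So we may write
\[
\zeta=c_1\cos\theta+c_2\sin\theta,\qquad \xi=\frac g{\omega_*}(c_3\sin\theta+c_4\cos\theta).
\]
The equations give $c_2+c_4=0$, $\omega_*(c_1-c_3)=-\varpi$ and $\omega_*(c_1-c_3)=\varpi$. The side conditions give $c_2=0$ and $c_1+c_3=0$. Hence all unknowns vanish.

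(ii) Take $p=S_\theta$ in Lemma~\ref{lem:iso}. Along the curve, $L$ is an analytic family of Fredholm operators of index zero that is invertible at one point. By the analytic Fredholm theorem, it is invertible outside a discrete set. \qed

\end{document}
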